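\documentclass[a4paper,12pt]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\EB{\mathbf{E}}
\def\F{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\WW{\mathcal{W}}
\def\eps{\varepsilon}
\def\qed{\rule{0.2cm}{0.2cm}}

\begin{document}

\title{Scalar conservation laws with stochastic forcing in infinite volume: stationary solutions and the Hwa--Kardar exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous scalar conservation law on $\R^N$, with a uniformly convex flux in one direction, driven by a spatially homogeneous noise of arbitrary strength. For every $N\geq2$ and every value of the mean, there is a unique homogeneous stationary solution. It is a function of the noise and attracts all homogeneous data with that mean. For the Burgers flux and a non-conservative noise, in dimensions two and three, we prove the anomalous scaling exponents predicted by Hwa and Kardar in 1989, with upper and lower bounds that match up to constants.
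\end{abstract}

\section{Introduction}

Let $\WW$ be a white noise on $\R\times\R^N$ and let $\F_t$ be the $\sigma$-field that it generates up to time $t$. We write $N=1+d$ and $z=(x,y)\in\R\times\R^d$, and we consider the equation
\begin{equation}\label{SCL}
du+\partial_xA(u)\,dt=\LL u\,dt+dW,\qquad \LL=\nu\partial_x^2+\Delta_y,\qquad z\in\R^N.
\end{equation}
Here $0<\nu\leq1$, and $dW(t,z)=\int g(z-z')\WW(dt,dz')$ with $g\in C_c^\infty(\R^N)$. The noise is called non-conservative when $\int g\neq0$. The flux $A\in C^\infty(\R)$ satisfies
\begin{equation}\label{HA}
A''\geq\alpha>0,\qquad A^{(k)}\mbox{ is bounded for each }k\geq2.
\end{equation}
Equation \eqref{SCL} is a parabolic approximation of the stochastic conservation law of Debussche and Vovelle \cite{DV10}, with flux $A(u)e_1$, but it is set on the whole space and the forcing does not decay at infinity.
\medskip

The existence and uniqueness of an invariant measure is singled out in \cite{DV10} as an important question. On the torus it is treated in \cite{EKMS} for the Burgers equation and in \cite{DV15} in any dimension. These arguments rely on the compactness of the domain. On the line, and for a noise that is a derivative in $x$, the question has been solved for the Burgers equation in several settings \cite{BCK,BL,DGR,Li}, and more general viscous conservation laws are treated in \cite{DDGLR}. In higher dimension there are results for the potential Burgers system, which is linearized by the Cole--Hopf transform \cite{Kifer,Dunlap}. For a nonlinear scalar conservation law on $\R^N$, $N\geq2$, with a smooth homogeneous forcing and no damping, we know of no construction of a stationary solution.
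\medskip

The problem comes with a precise prediction. For $A(u)=u^2/2$ and a non-conservative noise, \eqref{SCL} is the equation introduced by Hwa and Kardar \cite{HK} as a model of self-organized criticality. They argued by renormalization that, for $N<4$, the stationary state is asymptotically invariant under $(x,y,t,u)\to(\lambda x,\lambda^\zeta y,\lambda^{\mathsf z}t,\lambda^\chi u)$, with
\begin{equation}\label{exponents}
\mathsf z=\frac{6}{7-N},\qquad \zeta=\frac{3}{7-N},\qquad \chi=\frac{1-N}{7-N}.
\end{equation}
For $N=2$ these are the exponents $6/5$, $3/5$, $-1/5$ of Toner and Tu \cite{TT}, and \eqref{SCL} is the equation derived by Toner \cite{Toner} for the transverse velocity of a flock with birth and death. (Whether further terms matter for actual flocks is disputed \cite{CS}.) The linear equation has variance of order $\log t$ when $N=2$. The negative sign of $\chi$ asserts that the nonlinearity removes this divergence, which is the mechanism proposed for long-range order in two-dimensional flocks. The closest rigorous results on exponents, such as \cite{BQS,Yau,CGT}, concern a conservative noise and start from an explicit invariant measure. None is available here.
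\medskip

We prove two theorems. Theorem~\ref{th:stationary} states that, for $N\geq2$ and each $\theta\in\R$, Equation~\eqref{SCL} has a stationary solution $U^\theta$ with mean $\theta$ and finite variance, which attracts every homogeneous datum with spatial mean $\theta$. No smallness is assumed. The restriction on $N$ is necessary, by Proposition~\ref{prop:N1}. Theorem~\ref{th:exponents} establishes \eqref{exponents} for the Burgers flux and $N=2,3$. For $N=2$, for instance, it gives
$$
\mathrm{Var}\Big(\frac1L\int_0^LU^0dx\Big)\asymp L^{-2/5},\quad
\mathrm{Var}\big(\E[U^0(t,0)|\F_0]\big)\asymp t^{-1/3},\quad
\mathrm{Var}(X_t)\asymp t^{5/3},
$$
where $X_t$ is the displacement along $e_1$ of an infinitesimal perturbation. It also gives the sharp rate of mixing in $L^2$ of the invariant measure. The constants in these estimates do not depend on $\nu$. We do need the diffusion in $y$ and a flux in a single direction: the first-order equation on $\R^N$ with a general flux is not covered.
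\medskip

The proofs rest on two estimates for $\bar u_s=\E[u(t)|\F_{t-s}]$. The first is a conditional form of Oleinik's inequality, $\partial_x\bar u_s\leq1/(\alpha s)$, in which the noise does not appear. It allows us to replace $\bar u_s$ by its average over a length $L$, with an error of order $L/s$. The second estimate says that the noise of age between $s$ and $2s$ contributes at most $(s^{1-d/2}/L)^{1/2}$ to this average. The two errors balance at the value $s^{-d/6}$, which is summable over dyadic scales exactly when $d\geq1$.

Several ingredients come from earlier work. The invariance of the noise under shears is a basic tool in \cite{BCK,BL,DGR}. Its combination with convexity is modelled on the argument of Bakhtin and Dow \cite{BD} for the differentiability of shape functions. Uniqueness by dissipation of the $L^1$ distance goes back to Liggett \cite{Liggett} and is used on the line in \cite{DGR,DDGLR}. The dyadic argument of Section~\ref{sec:spread} is that of Peligrad and Utev \cite{PU}.
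\medskip

Section~\ref{sec:solutions} introduces homogeneous solutions and their characteristics. The a priori estimates are proved in Section~\ref{sec:apriori}. They are applied to stationary solutions in Section~\ref{sec:stationary} and to the exponents in Section~\ref{sec:exponents}.

\section{Homogeneous solutions}\label{sec:solutions}

\subsection{Definition}

Let $\EE$ be the space of smooth functions on $\R^N$ for which all the seminorms $\sup_z(1+|z|)^{-\eps}|\partial^\beta f(z)|$, $\eps>0$, $\beta\in\mathbb N^N$, are finite.

\begin{definition}[Regular field, homogeneous field]
A random element of $\EE$, or of $C([t_0,t_1];\EE)$, is regular if each of its seminorms has moments of all orders. A random field is homogeneous if its joint law with $\WW$, and with the other fields under consideration, is invariant under translations in $z$.
\end{definition}

For a homogeneous field $f$, we write $\E f$ and $\|f\|_p$ for the expectation and the $L^p(\Omega)$ norm of its value at any point. If $f$ is regular, then $\E\nabla f=0$. Conversely, by Sobolev embedding on unit cubes, $f$ is regular as soon as $\|\partial^\beta f\|_p<\infty$ for all $\beta$ and $p$. We denote by $[f]_\Lambda$ the average of $f$ over a box $\Lambda$, and by $[f]_L$ its average over the segment $[0,L]\times\{0\}$. If $\|f\|_1<\infty$, the averages over large cubes converge in $L^1(\Omega)$ by the ergodic theorem. Their limit is the {\it spatial mean} of $f$.

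The following result is proved in the appendix by classical arguments.

\begin{proposition}[Cauchy problem]\label{prop:Cauchy}
Let $u_0$ be regular and independent of the noise after time $t_0$. Almost surely, \eqref{SCL} has a unique solution $u\in C([t_0,\infty);\EE)$ with $u(t_0)=u_0$. It is regular on bounded time intervals, and $u(t)$ is a measurable function of $u_0$ and of the noise on $[t_0,t]$ which commutes with translations. Existence and uniqueness persist when $dW$ is replaced by $dW+\eps\,g*h\,dt$ with $h\in L^2(\R\times\R^N)$, and the solution is continuous in $\eps$.
\end{proposition}

We call $u$ a {\it homogeneous solution} when $u_0$ is regular and homogeneous. If necessary, $u_0$ is added to $\F_{t_0}$.

\subsection{Characteristics}

Let $B=(B^0,B')$ be an auxiliary Brownian motion in $\R\times\R^d$, with expectation $\EB$. Given $b\in C([0,t];\EE)$, the backward characteristic $\Gamma_s(z)=(\xi_s,\eta_s)$ issued from $(t,z)$ is defined for $0\leq s\leq t$ by
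$$
\xi_s=x-\int_0^sb(t-r,\xi_r,\eta_r)dr+\sqrt{2\nu}B^0_s,\qquad \eta_s=y+\sqrt2B'_s.
$$
For fixed $B$ this is a scalar ordinary differential equation with sublinear drift. Therefore $x\mapsto\xi_s(x,y)$ is an increasing diffeomorphism, and $\xi_s$ decreases when $b$ increases. The inverse $\Gamma_s^{-1}$ is the flow, from time $t-s$ to time $t$, of the forward equation
\begin{equation}\label{forward}
d\mathbf X=b(r,\mathbf X)e_1dr+(\sqrt{2\nu}\,d\tilde B^0,\sqrt2\,d\tilde B'),
\end{equation}
where $\tilde B$ is the time-reversed Brownian motion. If $b$ is regular, then $\sup_s|\xi_s|$ has moments of all orders. If $b$ is also homogeneous, then so is $\xi_s(z)-x$, and thus
\begin{equation}\label{meangap}
\E\EB[\xi_s(L,y)-\xi_s(0,y)]=L.
\end{equation}

\begin{lemma}[Representation]\label{lem:FK}
Let $k$ and $w$ be smooth in $z$ and have polynomial growth, together with their derivatives and the sources $F$, $f$. If $(\partial_t+b\partial_x-\LL)k=F$ and $\partial_tw+\partial_x(bw)-\LL w=f$, then
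\begin{align}
k(t,z)&=\EB\Big[k(0,\Gamma_t)+\int_0^tF(t-s,\Gamma_s)ds\Big],\label{FK1}\\
w(t,z)&=\EB\Big[w(0,\Gamma_t)\partial_x\xi_t+\int_0^tf(t-s,\Gamma_s)\partial_x\xi_s\,ds\Big].\label{FK2}
\end{align}
\end{lemma}

{\bf Proof:} this is the Feynman--Kac formula, since $\partial_x\xi_s=\exp(-\int_0^s\partial_xb\,dr)$. All the terms are integrable because $\sup_s|\Gamma_s|\leq C(1+\sup_s|B_s|)$ and $\partial_xb$ is sublinear. \qed
\medskip

When $f=0$, a change of variables in \eqref{FK2} gives $w(t)=w(0)P$, the image of the measure $w(0,z)dz$ by the transition kernel $P(z,dz')$ of \eqref{forward}. We will combine this with the mass transport principle. Let $\mathsf m$ be a non-negative random measure on $\R^N\times\R^N$ whose law is invariant under the diagonal action of $L\Z^N$, and let $Q=[0,L)^N$. Summation over the translates of $Q$ gives
\begin{equation}\label{MTP}
\E\,\mathsf m(Q\times\R^N)=\E\,\mathsf m(\R^N\times Q).
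\end{equation}

\begin{corollary}[Comparison, contraction]\label{cor:contraction}
Let $u$, $v$ be homogeneous solutions. Then $\E u(t)$ is constant and $\|u(t)-v(t)\|_1$ is non-increasing. If $u_0\leq v_0$, then $u\leq v$.
\end{corollary}

{\bf Proof:} for the first assertion, take the expectation of \eqref{SCL}. The difference $w=u-v$ solves
\begin{equation}\label{difference}
\partial_tw+\partial_x(bw)=\LL w,\qquad b=\int_0^1A'(v+\lambda w)d\lambda.
\end{equation}
Hence $w(t)=w(0)P$. This gives the comparison, and the contraction follows from \eqref{MTP} applied to $|w(0,z)|dz\,P(z,dz')$. \qed
\medskip

By truncation and mollification, every homogeneous field with $\|u_0\|_1<\infty$ is a limit of regular ones for $\|\cdot\|_1$. We define the solution with such a datum by continuity.

\subsection{Shear}

From now on, the time of observation is denoted by $t$ and we set
$$
\E_s=\E[\,\cdot\,|\F_{t-s}],\qquad \bar u_s=\E_su(t).
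$$
Thus $\E_s$ averages over the last $s$ units of time. Let $u$ be a homogeneous solution on $[0,t]$. For $c\in\R$, let $u^c$ be the solution with the same datum and the same noise, but with flux $A(u)+cu$. Define $k^c$ by
\begin{equation}\label{defk}
(\partial_t-\LL)k^c=A(u)-A(u^c)-cu^c,\qquad k^c(0)=0.
\end{equation}
By uniqueness for the heat equation, $\partial_xk^c=u^c-u$.

\begin{lemma}[Shear]\label{lem:shear}
Let $\WW^c$ be the image of $\WW$ by $(r,z)\mapsto(r,z+cre_1)$. Conditionally on $\F_0$, the pairs $(u^c,\WW)$ and $(u(r,z-cre_1),\WW^c)$ have the same law on $[0,t]$. Moreover,
\begin{equation}\label{meank}
\E_tk^c(t,z)=-\int_0^{ct}\bar u_t(z-re_1)dr.
\end{equation}
\end{lemma}

{\bf Proof:} the shear preserves time and the Lebesgue measure. So $\WW^c$ is a white noise, which generates the same filtration as $\WW$. The function $u(r,z-cre_1)$ solves the equation with flux $A(u)+cu$ and noise $\WW^c$. The first assertion follows by uniqueness.

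Let $m(r)$ and $j(r)$ be the conditional expectations of $u(r)$ and $A(u(r))$ given $\F_0$. They satisfy $\partial_rm+\partial_xj=\LL m$. Therefore $K(r,z)=-\int_0^{cr}m(r,z-se_1)ds$ satisfies
$$
(\partial_r-\LL)K(r,z)=j(r,z)-j(r,z-cre_1)-c\,m(r,z-cre_1),\qquad K(0)=0.
$$
By \eqref{defk} and the first assertion, $\E[k^c(r)|\F_0]$ solves the same problem. \qed

\section{A priori estimates}\label{sec:apriori}

In this section $u$ is a homogeneous solution on $[0,t]$, and the characteristics are those of $b=A'(u)$. Constants $C$ depend only on $\alpha$, $g$ and $N$. Constants $C_p$ may also depend on $p$.

\subsection{Oleinik inequalities}

\begin{proposition}[Conditional Oleinik inequality]\label{prop:Oleinik}
For $0<s\leq t$, almost surely,
$$
\partial_x\bar u_s\leq\frac1{\alpha s}.
$$
\end{proposition}

{\bf Proof:} after a change of the origin of time, we may assume $s=t$. Set
$$
k=\tfrac12(k^c+k^{-c}),\qquad v=\tfrac12(u^c+u^{-c}),\qquad e=\tfrac12(u^c-u^{-c}).
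$$
By \eqref{defk} and \eqref{HA},
\begin{align*}
(\partial_t-\LL)k&=A(u)-\tfrac12\big(A(v+e)+A(v-e)\big)-ce\\
&\leq A(u)-A(v)-\frac\alpha2e^2-ce\leq A(u)-A(v)+\frac{c^2}{2\alpha}.
\end{align*}
Since $v-u=\partial_xk$, we have $A(v)-A(u)=\tilde b\,\partial_xk$ with $\tilde b\in C([0,t];\EE)$. Then \eqref{FK1} gives $k(t)\leq c^2t/(2\alpha)$. We apply $\E_t$ and use \eqref{meank}:
$$
\frac12\int_0^{ct}\big(\bar u_t(z+re_1)-\bar u_t(z-re_1)\big)dr\leq\frac{c^2t}{2\alpha}.
$$
It remains to divide by $c^2t^2/2$ and to let $c\to0$. \qed
\medskip

For the Burgers flux, the shear also controls the mean displacement
$$
M_s(t,z)=\EB\xi_s(z)-x=-\EB\int_0^su(t-r,\Gamma_r)dr.
$$

\begin{lemma}[Mean displacement]\label{lem:M}
If $A(u)=u^2/2$, then, for $c\in\R$ and $s\leq t$,
\begin{equation}\label{kM}
k^c(t)\leq cM_t(t)+\frac{c^2t}2,\qquad \E_sM_s(t)=-s\bar u_s.
\end{equation}
\end{lemma}

{\bf Proof:} with $e=\partial_xk^c$, Equation \eqref{defk} reads
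$$
(\partial_t+u\partial_x-\LL)k^c=-cu-\tfrac12e^2-ce\leq-cu+\tfrac12c^2.
$$
The inequality follows from \eqref{FK1}. Apply $\E_t$ to it, use \eqref{meank}, divide by $c$ and let $c\to0$ from both sides. This gives the identity for $s=t$, hence for every $s$. \qed
\medskip

At small scales we use a standard version of Oleinik's inequality.

\begin{lemma}[One-sided bound]\label{lem:onesided}
For $p\geq3$, the function $Y(t)=\|(\partial_xu(t))^+\|_p$ satisfies $Y(t)\leq\max(C_p,Y(0))$ and $Y(t)\leq C_p(1+t^{-1})$.
\end{lemma}

{\bf Proof:} the derivative $q=\partial_xu$ satisfies
$$
dq=\big(\LL q-A'(u)\partial_xq-A''(u)q^2\big)dt+d\partial_xW.
$$
We apply It\^o's formula to $(q^+)^p$ and integrate by parts under the expectation, which homogeneity permits. This gives
$$
\frac d{dt}\E(q^+)^p\leq-(p-1)\alpha\,\E(q^+)^{p+1}+C_p\E(q^+)^{p-2}.
$$
By Jensen's inequality, $Y'\leq-\alpha Y^2/2$ whenever $Y\geq C_p$. \qed
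\medskip

We will use it together with the following inequality for a regular homogeneous field $f$:
\begin{equation}\label{local}
\|f\|_p\leq2\|[f]_1\|_p+2\|(\partial_xf)^+\|_p.
\end{equation}
To obtain \eqref{local}, bound $f(0)$ from above by means of its average on $[-1,0]\times\{0\}$, and from below by means of its average on $[0,1]\times\{0\}$.

\subsection{Sensitivity to the noise}

Let $Z$ be a function of $u(0)$ and of the noise on $[0,t]$. Replace $dW$ by $dW+\eps\,g*h\,dt$ on $[0,t]$. We say that $Z$ has derivative $\psi$ if it is $C^1$ in $\eps$ for each $h\in L^2$, with
$$
\frac{dZ}{d\eps}\Big|_{\eps=0}=\int_0^t\int_{\R^N}\psi_s(z')h(t-s,z')dz'ds,
$$
and if $Z$ and the $L^2$ norm of $\psi$ have moments of all orders. Then $\psi$ is the Malliavin derivative of $Z$, see \cite[Chapter 5]{Bogachev}. The Clark--Ocone formula \cite[Section 1.3]{Nualart} states that $Z-\E_tZ$ is the stochastic integral whose integrand at time $t-s$ is $\E_s\psi_s$. By It\^o's isometry and the Burkholder--Davis--Gundy inequality, for $0\leq\sigma\leq\tau\leq t$ and $p\geq1$,
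\begin{align}
\|\E_\sigma Z-\E_\tau Z\|_2^2&=\int_\sigma^\tau\E\,|\E_s\psi_s|^2_{L^2(\R^N)}ds,\label{CO1}\\
\|\E_\sigma Z-\E_\tau Z\|_{2p}^2&\leq C_p\int_\sigma^\tau\big\|\E_s\big(|\psi_s|_{L^\infty(\R^N)}|\psi_s|_{L^1(\R^N)}\big)\big\|_p\,ds.\label{CO2}
\end{align}

\begin{lemma}[Sensitivity]\label{lem:sensitivity}
Let $Z=[u(t)]_\Lambda$ with $\Lambda=[0,L]\times[0,R]^d$, $L>0$, $R\geq0$. Then
\begin{equation}\label{sens2}
\|\E_\sigma Z-\E_\tau Z\|_2^2\leq\frac CL\int_\sigma^\tau(1+s+R^2)^{-d/2}ds.
\end{equation}
If $A(u)=u^2/2$, then, for every $\theta\in\R$,
\begin{equation}\label{sensp}
\|\E_\sigma Z-\E_\tau Z\|_{2p}^2\leq\frac{C_p}{L^2}\int_\sigma^\tau(1+s)^{-d/2}\big(L+s\|\bar u_s-\theta\|_p\big)ds.
\end{equation}
\end{lemma}

{\bf Proof:} the difference quotients of $u$ with respect to $\eps$ solve \eqref{difference} with the source $g*h$. By \eqref{FK2} and the continuity in $\eps$,
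\begin{equation}\label{Du}
\frac{du(t,z)}{d\eps}=\EB\int_0^t(g*h)(t-s,\Gamma_s(z))\,\partial_x\xi_s(z)\,ds.
\end{equation}
After integration in $x$, we find that $Z$ has derivative
\begin{equation}\label{psi}
\psi_s(z')=\frac1L\int\varphi(dy)\,\EB\int_{\xi_s(0,y)}^{\xi_s(L,y)}g\big((x,y+\sqrt2B_s')-z'\big)dx,
\end{equation}
where $\varphi$ is the uniform probability on $[0,R]^d$. The function $y\mapsto\int_\R|g(x,y)|dx$ is bounded and integrable, and the density of $y+\sqrt2B'_s$ is at most $C\min(s^{-d/2},R^{-d})$. Therefore
$$
|\psi_s|_{L^\infty}\leq\frac CL(1+s+R^2)^{-d/2},\qquad
|\psi_s|_{L^1}\leq\frac CL\int\varphi(dy)\,\EB[\xi_s(L,y)-\xi_s(0,y)].
$$
Now \eqref{sens2} follows from \eqref{CO2} with $p=1$ and from \eqref{meangap}. For the Burgers flux, \eqref{kM} gives
$$
\E_s\EB[\xi_s(L,y)-\xi_s(0,y)]=L-s\big(\bar u_s(L,y)-\bar u_s(0,y)\big),
$$
and \eqref{sensp} follows. \qed

\subsection{Bounds uniform in time}

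\begin{proposition}[Uniform bounds]\label{prop:uniform}
Let $d\geq1$ and let $u(0)=\theta$ be constant. For all $t,s\geq0$,
\begin{equation}\label{memory}
\|\bar u_s-\theta\|_2\leq C(1+s)^{-d/6}.
\end{equation}
In particular $\|u(t)-\theta\|_2\leq C$. If $A(u)=u^2/2$, the same bounds hold in $L^p$ for every $p<\infty$, with a constant $C_p$.
\end{proposition}

{\bf Proof:} set $m_s=\bar u_s-\theta$. For $s\geq t$ we have $m_s=\E u(t)-\theta=0$. Proposition~\ref{prop:Oleinik} and Lemma~\ref{lem:sensitivity} thus hold without the restriction $s,\tau\leq t$.

Let $\tau\geq1$ and $L=\tau^{1-d/6}$. By Proposition~\ref{prop:Oleinik},
$$
m_\tau(L,0)\leq[m_\tau]_L+\frac{L}{2\alpha\tau},\qquad m_\tau(0,0)\geq[m_\tau]_L-\frac L{2\alpha\tau}.
$$
Moreover $[m_\tau]_L=[m_{2\tau}]_L+\E_\tau Z-\E_{2\tau}Z$, where $Z=[u(t)]_L$. We estimate the positive and negative parts separately. By convexity and homogeneity, for $q\geq1$,
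\begin{equation}\label{recursion}
\|m_\tau^\pm\|_q\leq\|m_{2\tau}^\pm\|_q+\|\E_\tau Z-\E_{2\tau}Z\|_q+\frac L{2\alpha\tau}.
\end{equation}
Take $q=2$. By \eqref{sens2}, the last two terms are at most
$$
C\big(\tau^{1-d/2}/L\big)^{1/2}+CL/\tau\leq C\tau^{-d/6}.
$$
We sum \eqref{recursion} over $\tau=2^js$, $j\geq0$, and obtain \eqref{memory} for $s\geq1$. Next, \eqref{sens2} with $L=1$, $\sigma=0$, $\tau=1$ gives
$$
\|[u(t)-\theta]_1\|_2\leq\|m_1\|_2+C\leq C.
$$
By \eqref{local} and Lemma~\ref{lem:onesided}, $\|u(t)-\theta\|_2\leq C$. This gives \eqref{memory} for $s\leq1$.

For the Burgers flux, suppose that the bound holds in $L^p$. Then $s\|m_s\|_p\leq C_pL$ in both of the above applications of Lemma~\ref{lem:sensitivity}. With \eqref{sensp} in place of \eqref{sens2}, the same argument gives the bound in $L^{2p}$. We conclude by induction. \qed
\medskip

For $s\geq1$, define the box
$$
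\Lambda_s=[0,s^{1-d/6}]\times[0,s^{1/2}]^d.
$$
Combining \eqref{memory} with \eqref{sens2} for $\sigma=0$ and $\tau=s$, we obtain, uniformly in $t$,
\begin{align}
\|[u(t)]_{\Lambda_s}-\theta\|_2&\leq Cs^{-d/6},\label{box}\\
\|[u(t)]_L-\theta\|_2^2&\leq Cs^{-d/3}+Cs^{1/2}/L.\label{line}
\end{align}
With $s=L^{6/5}$, the right-hand side of \eqref{line} is at most $CL^{-2/5}$ for $L\geq1$.

\section{Stationary solutions}\label{sec:stationary}

\begin{theorem}[Existence, uniqueness, attraction]\label{th:stationary}
Let $N\geq2$ and assume \eqref{HA}. Let $\theta\in\R$ and let $u_T$ be the solution to \eqref{SCL} with $u_T(-T)=\theta$.
\begin{enumerate}
\item As $T\to\infty$, $u_T(t,z)$ converges in $L^1(\Omega)$ to a limit $U^\theta(t,z)$. The field $U^\theta$ is an adapted function of the noise. It is stationary in $(t,z)$, non-decreasing in $\theta$, and has spatial mean $\theta$. It solves \eqref{SCL} in the sense of distributions, and on each interval $[t_0,\infty)$ it is the solution with datum $U^\theta(t_0)$.
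\item There is a constant $C=C(\alpha,g,N)$ such that $\|U^\theta-\theta\|_2\leq C$ and, for $t\geq1$,
$$
\big\|\E[U^\theta(t)|\F_0]-\theta\big\|_2+\big\|[U^\theta(0)]_{\Lambda_t}-\theta\big\|_2\leq Ct^{-(N-1)/6}.
$$
\item Let $v_0$ be a homogeneous field, independent of the noise, with $\|v_0\|_1<\infty$ and spatial mean $\theta$. The solution with $v(0)=v_0$ satisfies
$$
\lim_{t\to\infty}\|v(t)-U^\theta(t)\|_1=0.
$$
In particular, among the laws of such fields, that of $U^\theta(0)$ is the only invariant measure.
\end{enumerate}
\end{theorem}

We first check that the case $N=1$ has to be excluded.

\begin{proposition}[Dimension one]\label{prop:N1}
If $N=1$ and $\int g\neq0$, then \eqref{SCL} has no distributional solution that is stationary in $(t,x)$ with $\E u^2<\infty$.
\end{proposition}

{\bf Proof:} test the equation against $L^{-1}\varphi(t/L,x/L)$, where $\varphi\in C_c^\infty(\R^2)$ is not zero. The derivatives of $\varphi$ have zero integral. By the ergodic theorem, the terms that contain $u$ or $A(u)$ therefore tend to $0$ in $L^1(\Omega)$ as $L\to\infty$. But the noise term is Gaussian, and its variance tends to $(\int g)^2\iint\varphi^2>0$. \qed

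\subsection{Synchronization}

\begin{lemma}[Synchronization]\label{lem:sync}
Let $u$, $v$ be homogeneous solutions on $[0,\infty)$. Assume that, for all $t\geq0$ and $L\geq1$,
$$
\|u(t)\|_2+\|v(t)\|_2\leq K,\qquad\|[u(t)-v(t)]_L\|_1\leq\omega(L),
$$
where $\omega(L)\to0$ as $L\to\infty$. Then $\|u(t)-v(t)\|_1\to0$, at a rate that depends only on $K$, $\omega$, $A$, $\nu$ and $N$.
\end{lemma}

{\bf Proof:} let $w=u-v$ and $e(t)=\|w(t)\|_1$. We have $w(t+1)=w(t)P$, where $P$ is the kernel of \eqref{forward} on $[t,t+1]$ for the drift $b$ of \eqref{difference}. Tile $\R^N$ by cubes $Q$ of side $L$ and centre $z_Q$. For $z\in Q$, consider the path
$$
\Xi_r=z+r(z_Q-z)+(\sqrt{2\nu}B^0_r,\sqrt2B'_r),\qquad 0\leq r\leq1.
$$
The law $\pi_Q$ of $\Xi_1$ does not depend on $z$. By Girsanov's theorem, the relative entropy of $\pi_Q$ with respect to $P(z,\cdot)$ is at most
$$
J(z)=\frac1{4\nu}\EB\int_0^1\big(|z_Q-z|+|b(t+r,\Xi_r)|\big)^2dr.
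$$
Since $\Xi$ is independent of $b$ and $|b|\leq C(1+|u|+|v|)$, we have $\E J(z)\leq C_L$, with $C_L$ independent of $t$.

Fix $\lambda>0$. Let $a_Q^\pm$ be the mass of $w^\pm(t)\mathbf 1_{Q\cap\{J\leq\lambda\}}$, and write the image of this measure by $P$ as $a_Q^\pm P_Q^\pm$. If $a_Q^\pm>0$, the entropy of $\pi_Q$ with respect to the probability $P_Q^\pm$ is at most $\lambda$, by convexity. Hence $\int\log^+(d\pi_Q/dP_Q^\pm)d\pi_Q\leq\lambda+1$. By Markov's inequality, $P_Q^\pm\geq e^{-3(\lambda+1)}\pi_Q$ on a set of $\pi_Q$-measure at least $2/3$. The measure $P_Q^+\wedge P_Q^-$ thus has mass at least $c_\lambda=e^{-3(\lambda+1)}/3$. Now
\begin{align*}
|w(t+1)|&=|w(t)|P-2\,(w^+(t)P)\wedge(w^-(t)P)\\
&\leq|w(t)|P-2\sum_Q(a_Q^+\wedge a_Q^-)\,P_Q^+\wedge P_Q^-.
\end{align*}
By \eqref{MTP}, it follows that $e(t)-e(t+1)\geq2c_\lambda L^{-N}\E(a_Q^+\wedge a_Q^-)$. On the other hand,
$$
2(a_Q^+\wedge a_Q^-)\geq\int_Q|w(t)|-\Big|\int_Qw(t)\Big|-2\int_Q|w(t)|\mathbf 1_{J>\lambda}.
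$$
Setting $\delta=\omega(L)+2K(C_L/\lambda)^{1/2}$, we deduce
$$
e(t+1)\leq e(t)-c_\lambda\big(e(t)-\delta\big).
$$
Therefore $e(n)\leq\delta+(1-c_\lambda)^nK$. The function $e$ is non-increasing, and $\delta$ can be made arbitrarily small by choosing first $L$ and then $\lambda$. \qed

\subsection{Conclusion: proof of Theorem~\ref{th:stationary}}

{\bf 1. Existence:} let $T'>T$. By Proposition~\ref{prop:uniform} and \eqref{line}, the pair $(u_T,u_{T'})$ satisfies the hypotheses of Lemma~\ref{lem:sync} on $[-T,\infty)$, with $K$ and $\omega$ independent of $T$ and $T'$. So $u_T(t)$ is a Cauchy family for $\|\cdot\|_1$, uniformly for $t$ bounded below.

The limit $U^\theta$ is adapted and commutes with the translations of the noise in space and time. It has expectation $\theta$. Since the white noise is ergodic under spatial translations, it also has spatial mean $\theta$. Corollary~\ref{cor:contraction} shows that $U^\theta$ is monotone in $\theta$ and that it is the solution with datum $U^\theta(t_0)$. The bounds of the second assertion follow from \eqref{memory}, \eqref{box} and Fatou's lemma. The bound \eqref{line} passes to the limit in the same way.

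It remains to pass to the limit in $A(u_T)$. Let $I$ be a bounded time interval. It\^o's formula for $u_T^2$ bounds $\int_I\|\nabla u_T\|_2^2dt$ uniformly in $T$. It\^o's formula for $\int\varphi(1+u_T^2)^{1/2}dz$, with $\varphi\in C_c^\infty$ non-negative, bounds $\E\sup_I\int\varphi|u_T|dz$, because the associated entropy flux has quadratic growth. By the Gagliardo--Nirenberg inequality, $u_T$ is then bounded in probability in $L^{2+2/N}_{\rm loc}(\R\times\R^N)$. Hence $A(u_T)\to A(U^\theta)$ in probability in $L^1_{\rm loc}$, and $U^\theta$ is a distributional solution.
\medskip

{\bf 2. Attraction:} we may assume that $v_0$ is regular. Indeed, we can truncate and mollify $v_0$, add a translation-invariant random variable to restore the spatial mean, and use the contraction property. Let $u$ be the solution with $u(0)=\theta$. By the first step and stationarity, $\|u(t)-U^\theta(t)\|_1\to0$. It is therefore enough to estimate $w=v-u$.

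For a homogeneous field $f$, let $\Pi f$ be the limit in $L^2(\Omega)$ of the averages $L^{-1}\int_0^Lf(\cdot+re_1)dr$. Since $\Pi\partial_x=0$, we have $\Pi w(t)=e^{t\Delta_y}\Pi w(0)$. The spectral measure of $w(0)$ has no atom at the origin, because its spatial mean vanishes. Hence $\|\Pi w(t)\|_2\to0$. Given $\eps>0$, choose $t_0$ such that $\|\Pi w(t_0)\|_2\leq\eps$, and set
$$
H_L=-\int_0^L\Big(1-\frac rL\Big)w(t_0,\cdot+re_1)dr,\qquad H=n\tanh(H_L/n).
$$
We have $\partial_xH_L=w(t_0)-L^{-1}\int_0^Lw(t_0,\cdot+re_1)dr$. Taking $L$ large, and then $n$ large, we obtain a bounded, regular, homogeneous field $H$ with $\|w(t_0)-\partial_xH\|_1\leq2\eps$.

Let $\tilde v$ be the solution with $\tilde v(t_0)=u(t_0)+\partial_xH$. Then $\tilde v-u=\partial_xk$, where $(\partial_t-\LL)k=A(u)-A(\tilde v)$ and $k(t_0)=H$. Formula \eqref{FK1} gives $|k|\leq n$, and so $|[\tilde v-u]_{L'}|\leq2n/L'$ for all $L'$ and all $t\geq t_0$. By \eqref{local} and Lemma~\ref{lem:onesided}, this also bounds $\|\tilde v(t)\|_2$ uniformly in $t$. Lemma~\ref{lem:sync} now gives $\|\tilde v(t)-u(t)\|_1\to0$. By contraction, $\limsup_{t\to\infty}\|w(t)\|_1\leq2\eps$. \qed

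\section{Scaling exponents}\label{sec:exponents}

In this section $A(u)=u^2/2$ and $N\geq2$. Then $u^c+c$ is the solution to \eqref{SCL} with datum $u(0)+c$. By Lemma~\ref{lem:shear}, it is thus enough to consider $U=U^0$. By comparison, we also have
\begin{equation}\label{order}
c\,(u^c+c-u)\geq0.
\end{equation}

The field $U$ is regular. Indeed, Proposition~\ref{prop:uniform} shows that $u_T\to U$ in every $L^p(\Omega)$, so Duhamel's formula on $[t-1,t]$ passes to the limit. Let $n(\beta,p)$ be the norm of $z\mapsto U(t,z)$ in $C^\beta(\R^N;L^p(\Omega))$; it does not depend on $t$. The operator $\partial_xe^{r\LL}$ gains half a derivative at the integrable cost $r^{-3/4}$. Hence $n(\beta,2p)<\infty$ implies $n(\beta+1/2,p)<\infty$. All the results of Section~\ref{sec:apriori} on homogeneous solutions therefore apply to $U$, and
\begin{equation}\label{boundsU}
\|\bar U_s\|_p\leq C_p(1+s)^{-d/6},\qquad\|(\partial_xU)^+\|_p\leq C_p.
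\end{equation}

Let $X_t$ be the first coordinate of the solution to \eqref{forward} with $b=U$, issued from the origin at time $0$. By \eqref{FK2}, it is the position of an infinitesimal amount of mass added at the origin. Norms of random variables that depend on $B$ are taken with respect to $\E\EB$.

\begin{theorem}[Hwa--Kardar exponents]\label{th:exponents}
The following estimates hold for $t,L\geq1$, with constants that depend only on $g$ and $N$ (and on $\eps$ in the last one).
\begin{enumerate}
\item Let $F(u)=f(u(z_1),\dots,u(z_n))$, where $f\in C^1(\R^n)$ and $\sum_i\sup|\partial_if|\leq1$. Then
$$
\big\|\E[F(U(t))|\F_0]-\E F(U(t))\big\|_2\leq Ct^{-(N-1)/6}.
$$
\item If $N\in\{2,3\}$ and $\int g\neq0$, then
\begin{equation}\label{sharp}
\big\|\E[U(t)|\F_0]\big\|_2\asymp\big\|[U(0)]_{\Lambda_t}\big\|_2\asymp\frac{\|X_t\|_2}{t}\asymp t^{-(N-1)/6}.
\end{equation}
If $N=2$, then also $\|[U(0)]_L\|_2\asymp L^{-1/5}$.
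\item If $N\geq4$, then $\|X_t\|_2\leq C_\eps t^{1/2+\eps}$ for every $\eps>0$.
\end{enumerate}
\end{theorem}

In terms of $\lambda=t^{(7-N)/6}$, Estimate \eqref{sharp} says that a perturbation travels a distance $\lambda$ in time $\lambda^{\mathsf z}$, and that $U$ has size $\lambda^\chi$ on a box of length $\lambda$ and width $\lambda^\zeta$, with the exponents \eqref{exponents}. The last assertion shows that the anomalous spreading exponent disappears at $N=4$.

The main step is the upper bound on $X_t$. We fix $\gamma$ such that
\begin{equation}\label{gamma}
0<\gamma\leq d/6,\qquad\gamma<1/2,
\end{equation}
and we allow the constants to depend on it. For $d=1,2$ we will take $\gamma=d/6$.

\subsection{Mean displacement}

\begin{lemma}[Moments of the mean displacement]\label{lem:Mp}
For $\tau\geq1$ and $p<\infty$, we have $\|M_\tau\|_p\leq C_p\tau^{1-\gamma}$.
\end{lemma}

{\bf Proof:} we take $t=\tau$, $u=U$ on $[0,t]$, and $c=\pm t^{-\gamma}$. By \eqref{kM}, used with both signs of $c$, it is enough to prove that $Z=k^c(t,0)$ satisfies
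\begin{equation}\label{kp}
\|Z\|_p\leq C_pt^{1-2\gamma}.
\end{equation}
This bound holds for $\E_tZ$, by \eqref{meank} and \eqref{boundsU}.

We compute the derivative of $Z$. Let $\tilde u=u^c+c$, and let $\tilde\xi_s$ be its characteristic issued from $(t,0)$. Let $w$, $\tilde w$, $\dot k$ be the derivatives of $u$, $\tilde u$, $k^c$ with respect to $\eps$, and let $G=\int_0^xg*h\,dx'$. Define $V$ and $\tilde V$, with zero initial data, by
$$
(\partial_t-\LL)V=G-uw,\qquad(\partial_t-\LL)\tilde V=G-\tilde u\tilde w.
$$
Then $\partial_xV=w$ and $\partial_x\tilde V=\tilde w$, and \eqref{defk} gives $\dot k=\tilde V-V$. Applying \eqref{FK1} to $V$ and $\tilde V$, we find that $Z$ has derivative
$$
\psi_s(z')=\EB\int_{\xi_s}^{\tilde\xi_s}g\big((x,\sqrt2B'_s)-z'\big)dx.
$$
Thus $|\psi_s|_{L^\infty}\leq C(1+s)^{-d/2}\leq C(1+s)^{-3\gamma}$ and $|\psi_s|_{L^1}\leq C\,\EB|\tilde\xi_s-\xi_s|$. By \eqref{order}, the sign of $\tilde\xi_s-\xi_s$ is deterministic. The identity in \eqref{kM}, applied to $u$ and to $\tilde u$, therefore gives
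$$
\E_s\EB|\tilde\xi_s-\xi_s|=s\,\big|c+\E_su^c(t,0)-\E_su(t,0)\big|.
$$
By Lemma~\ref{lem:shear}, the two conditional expectations have the same law. By \eqref{boundsU}, the right-hand side has $L^p$ norm at most $C_p(1+s)^{1-\gamma}$. Then \eqref{CO2} and $\gamma<1/2$ give
$$
\|Z-\E_tZ\|_{2p}^2\leq C_p\int_0^t(1+s)^{1-4\gamma}ds\leq C_pt^{2-4\gamma}.
$$
This proves \eqref{kp}. \qed

\subsection{Spreading of characteristics}\label{sec:spread}

We will need Lemma~\ref{lem:Mp} at points that depend on the noise.

\begin{lemma}[Evaluation at a random point]\label{lem:random}
Let $m>0$ and let $H$ be a random continuous function on $\R$. Assume that $\|\sup_I|H|\|_p\leq C_pm$ for every $p$ and every interval $I$ of length $m$. Then, for $0<\kappa\leq1/2$ and any real random variable $\xi$,
$$
\|H(\xi)\|_2\leq C_\kappa\,m\,(1+\|\xi\|_2/m)^\kappa.
$$
\end{lemma}

{\bf Proof:} let $S=\sup_x(1+|x|/m)^{-\kappa}|H(x)|$, and choose $p\geq4$ with $p\kappa>1$. Summing over the intervals $[jm,(j+1)m]$, we get $\|S\|_p\leq C_\kappa m$. Since $|H(\xi)|\leq S(1+|\xi|/m)^\kappa$, H\"older's inequality gives the result. \qed

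\begin{proposition}[Spreading]\label{prop:spread}
Under \eqref{gamma}, we have $\|X_t\|_2\leq C(1+t)^{1-\gamma}$ for all $t\geq0$.
\end{proposition}

{\bf Proof:} let $\Gamma$ be the backward flow issued from time $t$. For fixed $B$, the first coordinate of $\Gamma_t^{-1}(0)$ exceeds $r$ if and only if $\xi_t(r,-\sqrt2B_t')<0$. By homogeneity, this event has the same probability as $\xi_t(0)<-r$. Hence
\begin{equation}\label{duality}
X_t\mbox{ and }-\xi_t(0)\mbox{ have the same law.}
\end{equation}
By stationarity, we may therefore study the backward characteristic $(\xi_s,\eta_s)_{s\geq0}$ issued from the origin at time $0$. Fix $T=2^n$ and set
$$
\ell=\max\Big(T^{1-\gamma},\sup_{s\leq T}\|\xi_s\|_2\Big),\qquad
D(\tau)=\sup_{0\leq s\leq T-\tau}\|\xi_{s+\tau}-\xi_s\|_2.
$$
These quantities are finite because $U$ is regular. Choose $\kappa\in(0,1/2]$ such that $a:=(1-\gamma)(1-\kappa)>1/2$.

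On an interval of length one, the supremum of $|U|$ is at most the sum of its two endpoint values and of the integral of $(\partial_xU)^+$. Since $\eta_s$ is independent of $U$, \eqref{boundsU} allows us to apply Lemma~\ref{lem:random} to $H=U(-s,\cdot,\eta_s)$ with $m=1$. We obtain $\|U(-s,\xi_s,\eta_s)\|_2\leq C\ell^\kappa$ for $s\leq T$, and so
\begin{equation}\label{short}
D(\tau)\leq C\ell^\kappa,\qquad\tau\leq1.
\end{equation}

Let $\mathcal G_s$ be generated by the whole noise $\WW$ and by $B$ up to time $s$. By the Markov property,
$$
\E\EB[\xi_{s+\tau}-\xi_s|\mathcal G_s]=H(\xi_s),\qquad H(x)=M_\tau(-s,(x,\eta_s)).
$$
The function $x+H(x)$ is non-decreasing. On an interval of length $m$, the supremum of $|H|$ is therefore at most $m$ plus its two endpoint values. For $1\leq\tau\leq T$, Lemmas~\ref{lem:Mp} and \ref{lem:random} with $m=\tau^{1-\gamma}\leq\ell$ give $\|H(\xi_s)\|_2\leq C\tau^a\ell^\kappa$. Expanding the square of the sum of two consecutive increments, we deduce
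$$
D(2\tau)^2\leq2D(\tau)^2+CD(\tau)\tau^a\ell^\kappa.
$$
Hence $D(2\tau)\leq\sqrt2D(\tau)+C\tau^a\ell^\kappa$. Since $a>1/2$, iteration from \eqref{short} gives $D(2^j)\leq C2^{ja}\ell^\kappa$ for $0\leq j\leq n$. Every $s\leq T$ is the sum of distinct powers $2^j$, $0\leq j\leq n$, and of a remainder less than one. It follows that $\ell\leq CT^a\ell^\kappa$, that is, $\ell\leq CT^{1-\gamma}$. \qed

\subsection{Conclusion: proof of Theorem~\ref{th:exponents}}

{\bf 1. Mixing:} by adding and subtracting a linear function, we may assume that $f$ is non-decreasing in each variable. Set
$$
G_\tau(z)=\E_\tau F(U(t,z+\cdot))-\E F(U(t)).
$$
Take $t-\tau$ as the origin of time, $u=U$ and $c>0$. By \eqref{order}, $F(u(t,z+\cdot))\leq F(u^c(t,z+\cdot))+c$. Lemma~\ref{lem:shear} then gives
$$
G_\tau(z)\leq G_\tau(z-c\tau e_1)+c,
$$
which replaces Proposition~\ref{prop:Oleinik}. Now let $Z=L^{-1}\int_0^LF(U(t,xe_1+\cdot))dx$. By \eqref{Du} and the chain rule, the derivative of $Z$ is dominated by a convex combination of $n$ expressions of the form \eqref{psi}, with $|g|$ in place of $g$ and segments starting at the points $z_i$. So \eqref{sens2} holds for $Z$, with $R=0$. Consequently $G_\tau$ satisfies \eqref{recursion} with $q=2$. Moreover $\|G_\tau\|_2\to0$ as $\tau\to\infty$, by the backward martingale theorem and the zero--one law. Summation over dyadic scales gives the first assertion.
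\medskip

{\bf 2. Upper bounds:} Proposition~\ref{prop:spread} gives the third assertion, on taking $\gamma$ close to $1/2$. It also gives the upper bound on $X_t$ in \eqref{sharp}, on taking $\gamma=d/6$. The other upper bounds are those of Theorem~\ref{th:stationary} and \eqref{line}.
\medskip

{\bf 3. Lower bounds:} let $d\in\{1,2\}$ and $Z=[U(0)]_{\Lambda_t}$. The time of observation is now $0$. Let $\phi$ be the uniform probability density on $\Lambda_t$. By \eqref{Du} and a change of variables, the derivative of $Z$ satisfies
$$
\E\psi_s(z')=\int\phi_s(z)g(z-z')dz,\qquad\phi_s(z)=\E\EB\,\phi(\Gamma_s^{-1}(z)).
$$
By homogeneity, $\phi_s$ is the density of $\Upsilon-\mathbf X_s$, where $\Upsilon$ is uniform on $\Lambda_t$ and $\mathbf X_s$ is an independent copy of the forward displacement in time $s$. Set
$$
Q_K=[-Kt^{1-d/6},Kt^{1-d/6}]\times[-Kt^{1/2},Kt^{1/2}]^d.
$$
For $s\leq2t$, Proposition~\ref{prop:spread} and Chebyshev's inequality show that $\phi_s$ has mass at most $CK^{-2}$ outside $Q_K$. Hence, if $g$ is supported in $[-K,K]^N$,
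$$
\Big|\int_{Q_{2K}}\E\psi_s\,dz'-\int g\Big|\leq CK^{-2}.
$$
Fix $K$ so that the right-hand side is at most $\frac12|\int g|$. By the Cauchy--Schwarz inequality,
$$
|\E\psi_s|_{L^2(\R^N)}^2\geq\frac{(\int g)^2}{4|Q_{2K}|}\geq c\,t^{-1-d/3},\qquad s\leq2t.
$$
Then \eqref{CO1} and Jensen's inequality give
$$
\|\E_tZ\|_2^2\geq\|\E_tZ-\E_{2t}Z\|_2^2\geq\int_t^{2t}|\E\psi_s|_{L^2(\R^N)}^2ds\geq c\,t^{-d/3}.
$$
Both $\|Z\|_2$ and $\|\bar U_t\|_2$ are at least $\|\E_tZ\|_2$. This gives the first two lower bounds in \eqref{sharp}. By \eqref{duality} and \eqref{kM},
$$
\|X_t\|_2\geq\|\E_tM_t\|_2=t\,\|\bar U_t\|_2,
$$
which gives the third. Finally, for $N=2$ and $t=L^{6/5}$, homogeneity gives $\|[U(0)]_L\|_2\geq\|Z\|_2\geq cL^{-1/5}$. \qed

\appendix
\section{Proof of Proposition~\ref{prop:Cauchy}}

We work on $[0,T]$ with $W(0)=0$. Constants may now depend on $A$, $\nu$ and $T$. The function $v=u-W$ has to solve
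\begin{equation}\label{eqv}
\partial_tv+A'(v+W)(\partial_xv+\partial_xW)=\LL v+\LL W.
\end{equation}
Let $\delta>0$ be small and $\rho(z)=(R^2+|z|^2)^{1/2}$. We choose $R=R_\delta\geq e^{1/\delta}$ so large that
$$
|u_0|\leq\rho^\delta,\qquad|W|+|\nabla W|+|\nabla^2W|\leq\delta\log\rho\quad\mbox{on }[0,T]\times\R^N.
$$
The suprema of $W$ and of its derivatives on unit cubes have Gaussian tails, and $u_0$ is regular. So $R_\delta$ can be chosen with moments of all orders.

Let $\Phi=\rho^{\delta(1+C_0t)}$, where $\delta(1+C_0T)\leq1$. We have
$$
1\leq\delta\log\rho\leq\Phi,\qquad|\partial_x\Phi|+|\LL\Phi|\leq C,\qquad|A'(\pm\Phi+W)|\leq C\Phi,
$$
with $C$ independent of $\delta$ and $C_0$. On the other hand, $\partial_t\Phi=C_0\delta\Phi\log\rho$. For $C_0$ large, $\Phi$ is therefore a supersolution of \eqref{eqv} and $-\Phi$ is a subsolution. The same holds if $u_0$ and $W$ are multiplied by a smooth cut-off $\vartheta(z/n)$. For such compactly supported data, classical parabolic theory gives a bounded solution $v_n$, and $|v_n|\leq\Phi$ by comparison.

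To estimate derivatives, we use Duhamel's formula
$$
v(t)=e^{t\LL}u_0+\int_0^te^{(t-r)\LL}\big(\LL W-\partial_xA(v+W)\big)dr.
$$
In H\"older spaces with polynomial weights, $\partial_xe^{r\LL}$ gains half a derivative with norm at most $Cr^{-3/4}$. By \eqref{HA} and induction, each seminorm of $v_n$ in $C([0,T];\EE)$ is bounded by a polynomial in finitely many $R_\delta$ and finitely many seminorms of $u_0$ and $W$, uniformly in $n$. Equation \eqref{eqv} then bounds $\partial_tv_n$. By Ascoli's theorem, a subsequence converges to a solution, which satisfies the same bounds.

Uniqueness follows from \eqref{difference} and \eqref{FK2}. It implies the convergence of the whole sequence, hence measurability and regularity, as well as commutation with translations. The construction is pathwise, and $\int_0^tg*h\,dr$ is bounded on $[0,T]\times\R^N$ together with all its derivatives in $z$. The construction therefore applies to the shifted noise, with bounds that are locally uniform in $\eps$. Compactness and uniqueness give the continuity in $\eps$. \qed

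\end{document}
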